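# On the length of universal exploration sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a universal exploration sequence for the connected graphs on at most $n$ vertices must have length $\Omega(n^5)$. The previous lower bound was $\Omega(n^4)$, and the classical probabilistic construction has length $O(n^5\log n)$. For maximum degree $\Delta$ we prove the bound $\Omega(\Delta^2n^3)$, again within a logarithmic factor of the truth. When the edges at every vertex are numbered according to one global order of the vertices, the optimal length is $\Theta(n^5)$. We also prove the bound $\Omega(n^5)$ for universal traversal sequences on graphs that need not be regular.

## 1 Introduction

An agent moves in an unknown connected graph. The vertices have no names, but the edges at each vertex are numbered. Aleliunas, Karp, Lipton, Lovász and Rackoff [1] proved that one list of instructions, of polynomial length, takes the agent through all the vertices of every such graph of order at most $n$.

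There are two standard kinds of instructions. In a *traversal sequence*, each instruction is the number of the next edge. In an *exploration sequence*, introduced by Koucký [10], it is an offset to be added to the number of the edge by which the agent arrived. Reingold [13] constructed universal exploration sequences in logarithmic space, and they are a basic subroutine for mobile agents (see, e.g., [6, 14]).

How long must these sequences be? A random walk reaches any given vertex in $O(n^3)$ expected steps, and there are $2^{O(n^2\log n)}$ numbered graphs. The argument of [1] therefore gives length $O(n^5\log n)$. For $d$-regular graphs, Kahn, Linial, Nisan and Saks [8] improved this to $O(dn^3\log n)$.

In the other direction, Borodin, Ruzzo and Tompa [3] proved the lower bound $\Omega(d^2n^2)$ for $d$-regular graphs with $3\le d\le n/3-2$. For linear $d$ this is $\Omega(n^4)$. Their method also applies to exploration sequences, and indeed to arbitrary deterministic agents; see Pattanayak [12]. Tompa [15], Buss and Tompa [4] and Dai and Flannery [5] obtained better bounds for small $d$, such as $\Omega(d^{0.57}n^{2.43})$, but none of these exceeds the order $n^4$. To our knowledge, for the class of all graphs the exponent has been known only to lie between $4$ and $5$.

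There is an obstacle to passing $n^4$. An agent that reads degrees and reacts to them can simulate the Metropolis walk of Nonaka, Ono, Sadakane and Yamashita [11], whose hitting times are $O(n^2)$; see also Kosowski [9]. The union bound then lets such an agent explore every graph in $O(n^4\log n)$ steps. A substantially better lower bound must thus use irregular graphs, and must distinguish a fixed sequence from an adaptive agent. This distinction needs some care, because a fixed integer is reduced modulo the degree and so acts differently at vertices of different degrees.

We show that the exponent is $5$, for both kinds of sequences.

### 1.1 Notation and terminology

Graphs are finite and simple, and have at least one edge. A *port labelling* numbers the edges at each vertex $v$ by $0,\dots,d(v)-1$. The two ends of an edge may have different numbers. A *dart* is a pair $(v,p)$, where $p$ is a port at $v$.

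We use two permutations of the set of darts. The first is $\rho(v,p)=(v,\,p+1\bmod d(v))$. The second is the involution $\theta$ that sends a dart to the dart at the other end of the same edge.

A sequence of integers $a=(a_1,\dots,a_T)$ and a dart $x_0$ define two walks $x_0,\dots,x_T$:

- the *exploration walk*, given by $x_i=\theta\rho^{a_i}(x_{i-1})$;
- the *traversal walk*, given by $x_i=\theta(v,\,a_i\bmod d(v))$, where $v$ is the vertex of $x_{i-1}$.

Under either rule, $x_i$ records the position of the agent at time $i$ and the port by which it arrived. A sequence is *universal* for a class of connected port-labelled graphs if its walk visits all vertices, in every graph of the class and from every starting dart.

Let $X(n,\Delta)$ be the least length of a universal exploration sequence for the connected port-labelled graphs with at most $n$ vertices and maximum degree at most $\Delta$. Put $X(n)=X(n,n-1)$. Some authors prescribe the starting port. This makes no difference, since a cyclic shift of the ports at a vertex does not affect exploration walks. Let $U(n)$ be the analogue of $X(n)$ for traversal sequences.

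A port labelling is *sorted* if, for some linear order of the vertex set, the ports at every vertex list its neighbours in increasing order. These are the labellings obtained by reading an adjacency matrix row by row. Let $X_{\rm sort}(n)$ be the analogue of $X(n)$ for sorted labellings.

Throughout, $n$ is sufficiently large, and $c,C$ are positive absolute constants, which we do not optimize.

### 1.2 Our results

The main theorem determines the optimal length up to a logarithmic factor, for every bound $\Delta\ge3$ on the degree.

**Theorem 1.** *For all $3\le\Delta<n$,*
$$c\,\Delta^2n^3\le X(n,\Delta)\le C\,\Delta^2n^3\log n .$$
*In particular, $c\,n^5\le X(n)\le C\,n^5\log n$.*

For sorted labellings the two bounds meet.

**Theorem 2.** $X_{\rm sort}(n)=\Theta(n^5)$.

Traversal sequences have the same exponent. By [8], they are therefore longer for general graphs than for regular graphs of any given degree, by a factor $\Omega(n/\log n)$.

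**Theorem 3.** $c\,n^5\le U(n)\le C\,n^5\log n$.

Finally, no way of choosing the offsets at random, however they are correlated, improves on the worst-case hitting time of the simple random walk by more than a constant factor.

**Theorem 4.** *Let $3\le\Delta<n$, and let $(a_1,a_2,\dots)$ be a random sequence of integers with an arbitrary distribution. There is a connected port-labelled graph with at most $n$ vertices and maximum degree at most $\Delta$, with a dart $x_0$ and a vertex $t$, such that the exploration walk from $x_0$ visits $t$ within $c\,\Delta n^2$ steps with probability at most $1/2$.*

The lower bounds are our contribution. The upper bounds follow by the method of [1], and we include their short proofs.

The hard graph is a double cover of a lollipop, and the exponent arises as $1+2+2$.

1. The path of the lollipop is replaced by a random subcubic graph, which we call a wire. Whatever the sequence, a walk that enters the wire at a given time crosses it with probability $O(1/n)$.
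2. The wire is attached to a dense graph, so that the walk enters it at a given time with probability $O(1/n^2)$. A sequence of length $T$ then crosses $O(T/n^3)$ times.
3. The dense part has $\Omega(n^2)$ independent cycles. If there are fewer crossings than cycles, some connected double cover has all the crossings in one sheet.

The third step is the argument of Borodin, Ruzzo and Tompa [3]. The wire is built by repeatedly joining a graph to its mirror image, as in Tompa's recursion for reflecting sequences [15]. Each junction is governed by a nonzero linear functional over $\mathbb F_2$. This device is modelled on the Schreier graphs of Grigorchuk's groups [7]; crossings of segments in such graphs are counted in [2]. We choose the functionals at random, in spaces of growing dimension, so that the whole recursion loses only a constant factor.

### 1.3 Organization

Section 2 collects the facts we need about double covers, and Section 3 constructs the wires. Theorems 1, 2 and 4 are proved in Section 4, and Theorem 3 in Section 5. Section 6 contains remarks and open questions.

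## 2 Preliminaries

Everything in this section holds for both rules.

### 2.1 Lifts

Let $G$ be a connected port-labelled graph. Call a set $F\subseteq E(G)$ *free* if $G-F$ is connected. The complement of a spanning tree is a free set of size $|E(G)|-|V(G)|+1$.

Given a free set $F$ and $\sigma\in\mathbb F_2^F$, extend $\sigma$ by zero to the other edges. The *lift* $G^\sigma$ has vertex set $V(G)\times\mathbb F_2$. For every edge $uv$ of $G$ and every $b\in\mathbb F_2$, it has an edge joining $(u,b)$ to $(v,b+\sigma(uv))$, with the same two ports as $uv$. We call $b$ the *sheet* of $(v,b)$. The lift is simple, and $(v,b)$ has the same degree as $v$.

**Lemma 2.1.**

(a) *A walk in $G^\sigma$ projects to the walk in $G$ that is driven by the same sequence from the projected dart. If it starts in sheet $0$, then its sheet at time $i$ is the sum of $\sigma$ over the first $i$ edges of the projected walk, counted with multiplicity.*

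(b) *If $\sigma\ne0$, then $G^\sigma$ is connected.*

(c) *If $G$ is sorted, then $G^\sigma$ is sorted with respect to the lexicographic order on $V(G)\times\mathbb F_2$.*

*Proof.* The projection preserves degrees and ports and commutes with $\theta$, which gives (a). Each sheet contains a copy of the connected graph $G-F$, and an edge with $\sigma=1$ joins the two sheets. This gives (b). The neighbours of $(v,b)$ have distinct first coordinates, so they are ordered as the neighbours of $v$ are. This gives (c). ∎

### 2.2 Hiding a vertex

We use the argument of [3] in the following form.

**Lemma 2.2.** *Let $F$ be a free set in $G$, let $t\in V(G)$, and consider a walk in $G$ driven by $a$. Suppose that the times at which the walk is at $t$ are covered by fewer than $|F|$ intervals, and that no edge of $F$ is traversed between two times in the same interval. Then in some connected lift of $G$, some walk driven by $a$ misses a vertex.*

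*Proof.* Lift the walk so that it starts in sheet $0$. By Lemma 2.1(a), its sheet at time $i$ is a linear form $L_i(\sigma)$ on $\mathbb F_2^F$. This form is the same for all times $i$ in one interval. Fewer than $|F|$ linear forms have a common zero $\sigma\ne0$. The lift $G^\sigma$ is connected, and the lifted walk never visits $(t,1)$. ∎

## 3 Wires

A *wire* is a connected port-labelled graph $W$ with two vertices of degree $1$, the *entrance* $s$ and the *exit* $t$, and with all other vertices of degree $3$. Write $s'$ for the neighbour of $s$, and $e=\theta(s,0)$ for the dart at which a walk arrives when it steps from $s$ to $s'$.

Fix one of the two rules and a sequence $a=(a_1,\dots,a_T)$. For $1\le i\le T$, consider the walk that starts from $e$ at time $i$ and is driven by $a_{i+1},\dots,a_T$. We call $i$ a *crossing time* if this walk reaches $t$ by time $T$ without first visiting $s$. Let $\operatorname{Cr}(W,a)$ be the set of crossing times.

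We need two types of wires. A *sorted wire* is one whose labelling is sorted with respect to an order in which $s$ comes first. A labelling of a graph of maximum degree at most $3$ is *consistent* if every edge has either port $0$ at both ends, or port $1$ at one end and port $2$ at the other.

**Theorem 3.1.** *For every $j\ge0$ there is a random wire $W_j$ with $14\cdot2^j-4j-12$ vertices such that, for either rule, every sequence $a$ and every time $i$,*
$$\mathbb P\big(i\in\operatorname{Cr}(W_j,a)\big)\le 2^{1-j}.$$
*We may take $W_j$ to be always sorted. Alternatively, we may take it to be always consistent.*

### 3.1 Doubling a wire

For $k\ge2$, let $Q_k$ be the cycle on $\mathbb Z_{2k+1}$ together with the chords $\{l,l+k\}$ for $1\le l\le k$. This is a simple graph in which $0$ has degree $2$ and every other vertex has degree $3$. It has $3k+1$ edges, and hence a free set $F$ of size $k+1$.

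To *cap* a wire $W$ by $Q_k$, identify its exit with the vertex $0$ of $Q_k$ and extend the port labelling of $W$ in any way. In the resulting graph $W^+$, all vertices other than $s$ have degree $3$, and $F$ is still free. Thus for every $\sigma\in\mathbb F_2^F\setminus\{0\}$, the lift $(W^+)^\sigma$ is a wire with entrance $(s,0)$ and exit $(s,1)$.

**Lemma 3.2.** *Fix $W$, its capping $W^+$ by $Q_k$, a sequence $a$ and a time $i$. Let $W'=(W^+)^\sigma$, where $\sigma$ is uniform in $\mathbb F_2^F\setminus\{0\}$. Then*
$$\mathbb P\big(i\in\operatorname{Cr}(W',a)\big)\le\frac{2^k}{2^{k+1}-1}\cdot\mathbf 1\big[i\in\operatorname{Cr}(W,a)\big].$$

*Proof.* Run the walk in $W^+$ from $e$ at time $i$, and stop it when it first visits $s$. This walk does not depend on $\sigma$. Since $ss'\notin F$, the corresponding walk in $W'$ is its lift starting in sheet $0$. The lift first reaches an end of $W'$ exactly when the walk in $W^+$ first reaches $s$.

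If this does not happen by time $T$, then $i$ is not a crossing time of $W'$. Otherwise, let $L(\sigma)$ be the sum of $\sigma$ along the stopped walk. Then $i\in\operatorname{Cr}(W',a)$ if and only if $L(\sigma)=1$.

Until it visits $t$, the stopped walk agrees with the walk in $W$. So if $i\notin\operatorname{Cr}(W,a)$, it never enters the cap, and $L=0$. In any case $L$ is a linear form on a space of dimension $k+1$. It therefore takes the value $1$ on at most $2^k$ of the $2^{k+1}-1$ nonzero vectors. ∎

*Proof of Theorem 3.1.* Let $W_0$ be the single edge $st$. Obtain $W_{j+1}$ from $W_j$ as in Lemma 3.2, with $k=j+2$ and an independent choice of $\sigma$. The numbers of vertices satisfy $w_0=2$ and $w_{j+1}=2(w_j+2j+4)$, so $w_j=14\cdot2^j-4j-12$. By Lemma 3.2,
$$\mathbb P\big(i\in\operatorname{Cr}(W_j,a)\big)\le\prod_{l=0}^{j-1}\frac1{2(1-2^{-l-3})}\le 2^{-j}\Big(1-\sum_{l\ge0}2^{-l-3}\Big)^{-1}=\frac43\cdot2^{-j}.$$

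It remains to choose the ports of the caps.

For a sorted wire, place the new vertices after all the old ones and use the sorted labelling. The old edge at $t$ keeps port $0$, so this extends the old labelling. By Lemma 2.1(c) the lift is sorted, and $(s,0)$ comes first.

For a consistent wire, give each chord port $0$ at both ends. Give the cycle edge $\{l,l+1\}$ port $1$ at $l$ and port $2$ at $l+1$. The capped wire is then consistent, and so are its lifts. ∎

### 3.2 Attaching a wire

Let $H$ be a connected graph, let $z\in V(H)$, and let $W$ be a wire, possibly capped. Form $G$ by identifying $s$ with $z$. We give $G$ any port labelling that agrees with that of $W$ at the vertices of $W-s$.

Consider a walk in $G$ that is driven by $a$ and starts at a vertex of $H$. We call $i$ a *passage* if step $i$ goes from $z$ to $s'$ and $i\in\operatorname{Cr}(W,a)$.

**Lemma 3.3.** *If there is no passage, then the walk does not visit $t$. If there are fewer than $|E(H)|-|V(H)|+1$ passages, then in some connected lift of $G$, some walk driven by $a$ misses a vertex.*

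*Proof.* Suppose that the walk is at $t$ at time $i'$. Let $i\le i'$ be the last step up to then that goes from $z$ to $s'$. The walk avoids $z$ during $[i,i']$. From time $i$ until it first reaches $t$, it agrees with the walk in $W$ started from $e$ at time $i$. Hence $i$ is a passage.

To each passage $i$, assign the longest interval that begins at $i$ and in which the walk avoids $z$. These intervals cover all visits to $t$, and no edge of $H$ is traversed within any of them. Apply Lemma 2.2, taking for $F$ the edges of $H$ outside a spanning tree of $H$. ∎

## 4 Exploration sequences

### 4.1 Lower bounds

The times at which the walk enters the wire depend on the wire, since they depend on the lengths of earlier excursions into it. They could therefore be correlated with the crossing times. We deal with this by using the fact that every step of an exploration walk permutes the darts.

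**Lemma 4.1.** *Let $G$ be as in Section 3.2, and let $H$ have $h$ edges. Choose $x_0$ uniformly among the $2h$ darts on the edges of $H$. Then the expected number of passages of the exploration walk from $x_0$ is at most $|\operatorname{Cr}(W,a)|/(2h)$.*

*Proof.* For every $i$, the map $x_0\mapsto x_i$ is injective. Step $i$ goes from $z$ to $s'$ exactly when $x_i=e$, and this holds for at most one $x_0$. Now sum over $i\in\operatorname{Cr}(W,a)$. ∎

We now fix the parameters. Let $j$ be the largest integer with $14\cdot2^j\le n/4$, so that
$$2^j>n/112.\tag{1}$$
Let $q=\lfloor n/8\rfloor$ and $D=\min\{\Delta,q\}$. For large $n$ we have $q\ge n/9$, $D\ge3$ and $D\ge\Delta/9$.

Take vertices $u_l,v_l$ for $l\in\mathbb Z_q$, and join $u_l$ to $v_l,v_{l+1},\dots,v_{l+D-1}$. Delete the edge $u_0v_2$. Call the resulting graph $H$, and put $z=u_0$. The edges $u_lv_l$ and $u_lv_{l+1}$ form a Hamilton cycle, so $H$ is connected. Moreover,
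$$h:=|E(H)|=Dq-1\ge\frac{\Delta n}{162},\qquad r:=|E(H)|-|V(H)|+1=(D-2)q\ge\frac{\Delta n}{243}.\tag{2}$$

Attach at $z$ the random sorted wire $W=W_j$ of Theorem 3.1, without a cap. Order the vertices of the resulting graph $G$ by listing $V(H)$ first, and then $W-s$ in its own order. Give $G$ the sorted labelling. As $s$ came first in $W$, this agrees with the labelling of $W$ on $W-s$.

The graph $G$ has at most $n/2$ vertices and maximum degree at most $\Delta$. Choose $x_0$ as in Lemma 4.1, independently of $W$. By Lemma 4.1 and Theorem 3.1, for every sequence of length $T$,
$$\mathbb E(\text{number of passages})\le\frac{T\,2^{1-j}}{2h}=\frac T{2^jh}.\tag{3}$$

*Proof of the lower bounds in Theorems 1 and 2.* Let $a$ have length $T<2^jhr$. By (3), some choice of $W$ and $x_0$ has fewer than $r$ passages. By Lemma 3.3, $a$ fails on a connected lift of $G$. This lift has at most $n$ vertices and maximum degree at most $\Delta$, and it is sorted by Lemma 2.1(c). By (1) and (2), $2^jhr\ge c\,\Delta^2n^3$. For Theorem 2, take $\Delta=n-1$. ∎

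*Proof of Theorem 4.* The distribution of $(G,x_0)$ does not depend on the sequence, so we may sample the two independently. Take $T=2^{j-1}h$, which is at least $c\,\Delta n^2$ by (1) and (2). By (3) and Lemma 3.3, the walk visits $t$ by time $T$ with probability at most $1/2$. The same bound therefore holds for some fixed value of $(G,x_0)$. ∎

### 4.2 Upper bounds

We run the argument of [1] on the darts, in the spirit of Koucký's reduction to cubic graphs [10]. Only the offsets $-1,0,1$ are needed.

*Proof of the upper bounds in Theorems 1 and 2.* Let $G$ be connected, with at most $n$ vertices and $m\le\Delta n/2$ edges. The blocks of offsets $(0)$, $(1,0)$ and $(-1,0)$ act on darts as $\theta$, $\rho$ and $\rho^{-1}$. Choosing blocks uniformly and independently gives a symmetric irreducible Markov chain on the $2m$ darts. Its mean return times equal $2m$. By conditioning on the first move from a dart $y$, we see that the expected time to reach $y$ from a dart one move away is at most $6m$.

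The degrees along a shortest path in $G$ sum to at most $3n$, since no vertex has more than three neighbours on the path. So from any dart, any vertex can be reached in at most $3n$ moves. The chain therefore reaches it in expected time at most $18mn\le9\Delta n^2$. By Markov's inequality and the Markov property, a sequence of $18\Delta n^2K$ random blocks misses a given vertex with probability at most $2^{-K}$.

If there are $N$ triples of a graph, a starting dart and a target vertex, then $K=\lfloor\log_2N\rfloor+1$ yields a universal sequence. For Theorem 1, listing the neighbours of each vertex in port order gives $N\le(n+1)^{\Delta n}n^3$. For Theorem 2, a sorted labelling is determined by an adjacency matrix, so $N\le2^{\binom n2}n^3$. ∎

## 5 Traversal sequences

Traversal walks can merge, so Lemma 4.1 is no longer available. Instead we fix the starting vertex and attach the wire at a random port. A consistent wire lets us trace every entry back to two particular terms of the sequence.

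### 5.1 The graph

Let $j$ be as in (1), and let $d=3\lfloor n/24\rfloor$. Take $K_{d,d}$ with parts $\{u_0,\dots,u_{d-1}\}$ and $\{v_0,\dots,v_{d-1}\}$. At every $u_l$, let port $p$ lead to $v_p$. At every $v_l$, let port $p$ lead to $u_p$.

Choose $\alpha,\beta\in\{0,\dots,d-1\}$ with $3\mid\alpha$ and $3\nmid\beta$. Delete the edge $u_\alpha v_\beta$, and join the freed port $\beta$ of $u_\alpha$ to a new leaf. The resulting graph $H$ is connected, with $d^2$ edges and $2d+1$ vertices.

Let $W$ be a consistent wire of the size given in Theorem 3.1. Cap it consistently by $Q_2$ to obtain $W^+$. Attach $W^+$ to $H$ at $z=v_\beta$, giving the edge $zs'$ the freed port $\alpha$ at $z$. The resulting graph $G$ has at most $2d+14\cdot2^j\le n/2$ vertices. We consider the traversal walk in $G$ that starts at $u_0$.

**Lemma 5.1.** *For each $i$ there is an index $\tau(i)$, depending on $W$ and $a$ but not on $\alpha$ or $\beta$, such that if step $i$ goes from $z$ to $s'$, then*
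$$a_i\equiv\alpha\quad\text{and}\quad a_{\tau(i)}\equiv\beta\pmod d.$$

*Proof.* Define maps $g_0,g_1,g_2$ on $V(W^+)$ as follows. For $v\ne s$, let $g_b(v)$ be the neighbour of $v$ through port $b$. Put $g_0(s)=s'$ and $g_1(s)=g_2(s)=s$. By consistency, $g_0$ is an involution and $g_1,g_2$ are inverse to each other. In particular, all three are permutations. We read their subscripts modulo $3$.

Run these permutations backwards from time $i$: set
$$y_i=s',\qquad y_{l-1}=g_{a_l}^{-1}(y_l)\quad(1\le l\le i).$$
Let $\tau(i)$ be the largest $l$ with $1\le l<i$ such that $y_l=s$ and $3\nmid a_l$. If there is no such $l$, put $\tau(i)=i$. This definition does not involve $\alpha$ or $\beta$.

Suppose that step $i$ goes from $z$ to $s'$. Let $l_0<i$ be the last step before $i$ at which the walk arrives at $z$ from $H-z$. Such a step exists because the walk starts at $u_0$. It comes from a vertex $u_p$ through port $\beta$, so $a_{l_0}\equiv\beta\pmod d$. As $3\mid d$, we have $3\nmid a_{l_0}$.

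By the choice of $l_0$, the walk stays in $W^+$ during $[l_0,i]$. Each step $l\in(l_0,i]$ taken from $z$ thus has $a_l\equiv\alpha\pmod d$. This includes step $i$. For such a step, $3\mid a_l$, and the walk moves according to $g_{a_l}$. The steps from the other vertices of $W^+$ do so by definition. Since the maps $g_b$ are injective, the position of the walk at time $l$ is $y_l$ for all $l\in[l_0,i]$.

Finally, if $l_0<l<i$ and $y_l=s$, then the walk came from $s'$ through port $0$, so $3\mid a_l$. Hence $\tau(i)=l_0$. ∎

### 5.2 Proof of Theorem 3

Let $W$ be the random consistent wire of Theorem 3.1. Choose $\alpha$ and $\beta$ uniformly among their $d/3$ and $2d/3$ allowed values, independently of each other and of $W$. By Lemma 5.1, given $W$, step $i$ goes from $z$ to $s'$ with probability at most $9/(2d^2)$. Therefore
$$\mathbb E(\text{number of passages})\le T\cdot2^{1-j}\cdot\frac9{2d^2}=\frac{9T}{2^jd^2}.$$

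Suppose that $T<2^jd^3(d-2)/9$. Then some outcome has fewer than $d^2-2d=|E(H)|-|V(H)|+1$ passages. By Lemma 3.3, the sequence fails on a connected graph with at most $n$ vertices. Together with (1), this gives $U(n)\ge c\,n^5$.

For the upper bound, choose the terms uniformly and independently from $\{1,\dots,n!\}$. On every graph with at most $n$ vertices, the traversal walk is then a simple random walk, whose expected hitting times are at most $n^3$ [1]. The union bound of Section 4.2 gives length $O(n^5\log n)$. ∎

## 6 Concluding remarks

For arbitrary port labellings, a factor $\log n$ remains between the bounds, and we do not know whether $X(n)=\Theta(n^5\log n)$. The upper bound argument shows that any family of $2^{O(n^2)}$ labelled graphs has a universal sequence of length $O(n^5)$. Gaining the logarithm would therefore require a much larger family of hard instances than ours.

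The proofs in Section 4.1 use only two properties of the exploration rule: each step is determined by the time, the degree and the entry port, and each step permutes the darts. So the lower bounds of Theorems 1, 2 and 4 remain valid if the $i$th instruction specifies, separately for every degree $d$, an arbitrary permutation of $\{0,\dots,d-1\}$ that turns the entry port into the exit port.

The proof of Theorem 3, on the other hand, uses the fact that $a_i\bmod d$ determines $a_i\bmod3$. It would be interesting to know whether a table that prescribes an exit port for each time and each degree must also have $\Omega(n^5)$ rows.
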